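\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\dB}[1]{\dot B^{#1}_{1,1}}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\Delta}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ideal MHD at the critical regularity]{Global solutions of the ideal incompressible MHD system at the critical regularity, and 3-D vortex patches}
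\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inviscid, non-resistive, incompressible MHD system on $\R^d$, $d\ge2$, near a uniform magnetic field. We prove global wellposedness for small data in the scale invariant Besov space $\dB d$. This space is one derivative below the classical theory, and its elements need not be H\"older continuous. We also prove that three-dimensional vortex and current patches evolve globally in a strong field, provided that the field lines do not linger along their boundary. Such a patch splits into two, whose boundaries stay uniformly of class $C^{1,\gamma}$. Both results come from one theorem in Lagrangian coordinates adapted to the field lines. There the system is a one-dimensional wave equation with a nonlocal null form, which we solve by contraction in anisotropic Besov spaces.
\end{abstract}

\maketitle

\noindent{\sl Keywords:} Ideal MHD system, critical spaces, vortex patches, Lagrangian coordinates

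\noindent{\sl AMS Subject Classification:} 35Q35, 76W05, 76B03

\section{Introduction}

This paper concerns the Cauchy problem for the ideal incompressible MHD system on $\R^d$, $d\ge2$:
\begin{equation}\label{1.1}
\left\{\begin{aligned}
&\p_tu+u\cdot\na u+\na q=B\cdot\na B,\\
&\p_tB+u\cdot\na B=B\cdot\na u,\\
&\dive u=\dive B=0.
\end{aligned}\right.
\end{equation}
The unknowns are the velocity $u$, the magnetic field $B$ and the total pressure $q$. We work near the equilibrium $(u,B)=(0,e)$, where $e=(0,\dots,0,1)$. With $B=e+b$ and $z^\pm=u\pm b$, the system becomes
\begin{equation}\label{1.2}
\p_tz^\pm+(\mp e+z^\mp)\cdot\na z^\pm+\na q=0,\qquad \dive z^\pm=0,\qquad z^\pm|_{t=0}=z_0^\pm .
\end{equation}

The classical local theory of \eqref{1.1} is set in spaces of Lipschitz functions, such as $B^{1+d/r}_{r,1}$ \cite{MY}. For $B=0$ it cannot be lowered even to the borderline Sobolev space \cite{BL}. Bardos, Sulem and Sulem \cite{BSS} showed that \eqref{1.2} has global solutions for small data in weighted H\"older spaces, because $z^+$ and $z^-$ travel in opposite directions. Cai and Lei \cite{CL}, He, Xu and Yu \cite{HXY}, and Wei and Zhang \cite{WZ} gave new proofs which allow small dissipation; see also \cite{JRZ}. In all of these works the data are at least Lipschitz and decay along the field. In two dimensions, global solutions with one smooth interface tangent to the field were recently obtained in \cite{CL2,Cai}.

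We address two problems that these results leave open. The first is wellposedness at the critical regularity. The system \eqref{1.2} is invariant under $z^\pm\mapsto z^\pm(\lambda t,\lambda x)$, so the critical spaces are those which scale like $L^\infty$. For incompressible Hookean elastodynamics, local results below the Lipschitz threshold are due to Andersson and Kapitanski \cite{AK} and H. Zhang \cite{HZ}, and the critical problem was solved by Z. Zhang and Y. Zhou \cite{ZZ}. Elastic waves disperse in every direction. Alfv\'en waves do not disperse at all, so those arguments do not apply to \eqref{1.2}.

The second is the vortex patch problem. For the Euler equations, the regularity of the boundary persists globally in the plane \cite{Ch,BC} and locally in time in $\R^3$ \cite{GS}. For \eqref{1.1}, Hmidi \cite{Hm} obtained a local result in the plane when the boundary of the patch is a magnetic field line. We know of no published global result for three-dimensional patches without symmetry in an ideal fluid.

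Our first result solves the critical problem.

\begin{thm}\label{th1}
Let $d\ge2$. There exist $c_0,C>0$ with the following property. Let $z_0^\pm\in\dB d(\R^d)$ be divergence free, with
\[
\e:=\|z_0^+\|_{\dB d}+\|z_0^-\|_{\dB d}\le c_0 .
\]
Then \eqref{1.2} has a global solution such that
\begin{equation}\label{1.3}
z^\pm\in C([0,\infty);\dB d),\qquad \na q\in L^1(\R^+;\dB d),
\end{equation}
\begin{equation}\label{1.4}
\sup_{t\ge0}\|z^\pm(t)\|_{\dB d}\le C\e,\qquad \|\na q\|_{L^1(\R^+;\dB d)}\le C\e^2 .
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] on every interval $[0,T]$ it is the only solution with the regularity \eqref{1.3};
\item[(ii)] the map $z_0^\pm\mapsto z^\pm$ is continuous from $\dB d$ to $C([0,T];\dB d)$ for every $T$;
\item[(iii)] if also $z_0^\pm\in\dB{d+1}$, then $\na z^\pm\in L^\infty(\R^+\times\R^d)$.
\end{itemize}
\end{thm}

For a bounded domain $D\subset\R^3$, let $C^\gamma_D$ be the space of functions whose restrictions to $D$ and to $\R^3\setminus\overline D$ are bounded and $\gamma$-H\"older continuous. Our result on patches uses the following notion.

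\begin{defi}\label{def1}
A Lipschitz vector field $B_0$ is $(\alpha,M)$-transversal to $\p D$ if every integral curve $x(s)$ of $B_0$ satisfies
\[
\bigl|\{s\in\R:\ \dist(x(s),\p D)<h\}\bigr|\le Mh^\alpha\qquad\text{for all }0<h<1 .
\]
\end{defi}

\begin{thm}\label{th2}
Let $0<\gamma<\alpha<1$ and $M>0$, and let $D\subset\R^3$ be a bounded domain of class $C^{1,\alpha}$. There exist $c_1,C>0$ with the following property. Let $z_0^\pm\in L^2(\R^3)$ be divergence free, with $\curl z_0^\pm$ supported in $\overline D$ and
\[
\e:=\|\curl z_0^+\|_{C^\alpha_D}+\|\curl z_0^-\|_{C^\alpha_D}\le c_1 .
\]
Assume that $B_0$ is $(\alpha,M)$-transversal to $\p D$. Then \eqref{1.2} has a unique global solution in $L^\infty_{\rm loc}([0,\infty);L^2\cap W^{1,\infty})$. If $\Phi^\pm_t$ is the flow of $u\mp B$ and $D^\pm_t=\Phi^\pm_t(D)$, then for all $t\ge0$
\begin{equation}\label{1.5}
\|\na\Phi_t^\pm-I\|_{C^\gamma(\R^3)}+\|\na z^\pm(t)\|_{C^\gamma_{D_t^\pm}}\le C\e .
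\end{equation}
In particular the boundaries $\p D^\pm_t$ are of class $C^{1,\gamma}$, uniformly in time.
\end{thm}

\begin{rmk}
If $(u,B,q)$ solves \eqref{1.1}, so does $(\mu u,\mu B,\mu^2q)(\mu t,x)$. Hence every perturbation in $\dB d$ is allowed once the background field is strong enough, and the same holds for patches which satisfy the transversality condition uniformly. The data in (iii) are dense. So the flow of Theorem \ref{th1} is the unique continuous extension of the flow on Lipschitz data.
\end{rmk}

\begin{rmk}
Field lines are always tangent to a closed surface somewhere, and Definition \ref{def1} allows this. Here are two examples.
\begin{itemize}
\item[(a)] Let $D=\{\varphi<0\}$ with $\varphi$ smooth and uniformly convex. Field lines have curvature $O(\e)$, so $\varphi(x(s))$ is uniformly convex near $D$. The condition then holds for all small data, with any $\alpha\le\frac12$ and $M=M(D)$.
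\item[(b)] Let $B_0=e$, and let $\p D$ be smooth, with contact of order at most $m$ with vertical lines. The condition holds with $\alpha=1/m$. This covers every real analytic boundary.
\end{itemize}
\end{rmk}

\begin{rmk}
The following heuristic explains the choice of $\dB d$. A wave packet of amplitude $a$, width $\lambda^{-1}$ and length $\ell\gg\lambda^{-1}$ has norm about $a(\lambda\ell)^{1/r}$ in the critical space $\dot B^{d/r}_{r,1}$. It deforms an oncoming wave by an amount $a\lambda\ell$. Only the norm with $r=1$ controls this number. We do not prove illposedness for $r>1$, and we do not treat large data in a field of fixed strength.
\end{rmk}

\noindent{\bf Notations.} We write $y=(y',s)\in\R^{d-1}\times\R$ and $(\na f)_{ij}=\p_jf^i$. The first two differentials of the determinant at a matrix $N$ are $\det'(N)[\cdot]$ and $\det''(N)[\cdot,\cdot]$. The operators $\D_j$, $j\in\mathbb Z$, are the homogeneous dyadic blocks on $\R^d$, and $S_\ell=\sum_{j<\ell}\D_j$; see \cite{BCD}. The space $\dB\tau$, $0<\tau\le d$, is the completion of $C_c^\infty$ for the norm $\sum_j2^{j\tau}\|\D_jf\|_{L^1}$. Thus $\dB d\subset C_0$. We write $a\lesssim b$ for $a\le Cb$.

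\section{Lagrangian formulation of the system \eqref{1.1}}

Lin, Xu and Zhang \cite{LXZ} treated the viscous non-resistive system by choosing the initial labels so that the magnetic tension becomes a constant coefficient second derivative of the displacement. They then used anisotropic Littlewood--Paley theory to obtain an estimate which is integrable in time. We follow this idea. As in \cite{AZ}, we only straighten the field lines, so no admissibility condition is needed.

Define $X_0=y+Y_0$ and $X=y+Y$ by
\begin{equation}\label{2.1}
\p_sX_0=B_0(X_0),\quad X_0(y',0)=(y',0),\qquad\p_tX=u(t,X),\quad X|_{t=0}=X_0 .
\end{equation}
For a smooth solution the induction equation gives $\p_sX=B(t,X)$. Put
\[
L_\pm=\p_t\pm\p_s,\qquad \zeta^\pm=L_\pm Y=z^\pm\circ X,\qquad F=(\na q)\circ X .
\]
Then \eqref{1.2} reads
\begin{equation}\label{2.2}
\left\{\begin{aligned}
&Y_{tt}-Y_{ss}=-F,\\
&(I+\na Y)^T\na F\ \text{ is symmetric},\\
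&L_\pm\det(I+\na Y)=0,\\
&Y|_{t=0}=Y_0,\qquad L_\pm Y|_{t=0}=\zeta_0^\pm .
\end{aligned}\right.
\end{equation}
The data satisfy
\begin{equation}\label{2.3}
\zeta_0^+-\zeta_0^-=2\p_sY_0,\qquad {\det}'(I+\na Y_0)[\na\zeta_0^\pm]=0 .
\end{equation}

We now describe the function spaces. For functions of $(t,s)\in\R^+\times\R$ we use $L^1_{t,s}$, $L^\infty_{t,s}$ and the two spaces $E_\pm$ with norms
\[
\|f\|_{E_\pm}=\int_\R\operatorname*{ess\,sup}_{t>0}|f(t,a\mp t)|\,da .
\]
For functions of $s$ alone we use $L^1_s$ and $L^\infty_s$. Below, $E$ is any of these spaces.

\begin{defi}\label{def2}
Fix $1\le p<\infty$ and $0\le\gamma\le1$, and let $\sigma=(d-1)/p$. Set
\[
\|f\|_{p,E}=\bigl\|\,\|f(\cdot,y',\cdot)\|_E\bigr\|_{L^p(\R^{d-1}_{y'})},\qquad
\|f\|_{\cB^\tau(E)}=\sum_{j\in\mathbb Z}2^{j\tau}\|\D_jf\|_{p,E},
\]
and define $\|f\|_{\infty,E}$ in the same way. The space $\cB(E)$ consists of all $f=\sum_j\D_jf$ for which
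\[
\|f\|_{\cB(E)}:=\|f\|_{\cB^\sigma(E)}+\|f\|_{\cB^{\sigma+\gamma}(E)}<\infty .
\]
\end{defi}

The order of integration matters: we integrate along each field line first. For $p=1$ one has $\cB^\tau(L^1_s)=\dB\tau$. When we assume $\na\zeta_0^\pm\in\cB(L^1_s)$ or $\na F\in\cB(L^1_{t,s})$, we always fix the additive constant by requiring $\zeta_0^\pm=\sum\D_j\zeta_0^\pm$ and $F=\sum\D_jF$.

\begin{thm}\label{T}
There exist $\e_0,C>0$, depending only on $d,p,\gamma$, with the following property. Assume \eqref{2.3} and
\[
\cE_0:=\|\na Y_0\|_{\cB(L^\infty_s)}+\sum_\pm\|\na\zeta_0^\pm\|_{\cB(L^1_s)}\le\e_0 .
\]
Then \eqref{2.2} has a global solution with $Y\in C^1$ and
\begin{equation}\label{2.4}
\begin{gathered}
\|\na Y\|_{\cB(L^\infty_{t,s})}+\sum_\pm\bigl(\|\zeta^\pm\|_{L^\infty}+\|\na\zeta^\pm\|_{\cB(E_\pm)}\bigr)\le C\cE_0,\\
\|\na F\|_{\cB(L^1_{t,s})}\le C\cE_0^2 .
\end{gathered}
\end{equation}
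It has the following properties.
\begin{itemize}
\item[(i)] On $[0,T]$ it is the only solution with $\na F\in\cB(L^1((0,T)\times\R))$.
\item[(ii)] It depends on the data in a Lipschitz way in the above norms.
\item[(iii)] $\na\zeta^\pm(t,y',s\mp t)$ converges in $\cB(L^1_s)$ as $t\to\infty$.
\item[(iv)] The fields $z^\pm=\zeta^\pm\circ X^{-1}$ are continuous, belong to $W^{1,1}_{\rm loc}$, and solve \eqref{1.2} with $\na q=F\circ X^{-1}$.
\end{itemize}
\end{thm}

\begin{rmk}
For $\gamma=0$ the quantity $\cE_0$ is scale invariant. If $B_0=e$, the hypothesis is just that $\na u_0$ is small in $\cB(L^1_s)$. Taking $p>(d-1)/\theta$, this allows compactly supported velocities which behave like $|x_d-f(x')|^\theta$ near a smooth graph, for any $\theta\in(0,1)$.
\end{rmk}

\noindent{\bf Scheme of the proofs.} In \cite{LXZ} the viscosity gives $\na u\in L^1(\R^+;L^\infty)$. Here this bound is false, even for a free wave. We replace it by the integrability of $\na\zeta^\pm$ along the characteristics of the opposite family. This bounds $\na Y$, and it makes the product $\na\zeta^+\na\zeta^-$ integrable in $(t,s)$. The same mechanism underlies the $L^1$ theory of wave maps on $\R^{1+1}$ by Keel and Tao \cite{KT}.

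The force $F$ solves a div-curl system whose coefficients involve only $\na Y$, so no derivative is lost and a contraction argument applies. The absence of derivative loss in Lagrangian variables goes back to Ebin and Marsden \cite{EM}. It was exploited in critical spaces in \cite{DM,ZZ}, and the polynomial form of the div-curl system is that of the Cauchy invariants, as used in \cite{ZF}. Theorem \ref{th1} is the case $p=1$ of Theorem \ref{T}, while Theorem \ref{th2} needs $p$ large.

Section 3 contains the Littlewood--Paley tools and Section 4 the main estimates. Theorem \ref{T} is proved in Section 5, and Theorems \ref{th1} and \ref{th2} in Section 6. Two technical lemmas are given in the Appendices.

\section{Preliminary}

\subsection{The linearized system}
If $F=0$, then $\zeta^\pm=\zeta_0^\pm(y',s\pm t)$. The spaces $E_\pm$ are modelled on these waves. By definition, $f\in E_\pm$ means that $|f(t,s)|\le f^*(s\pm t)$ with $f^*\in L^1(\R)$. The change of variables $(t,s)\mapsto(s+t,s-t)$ therefore gives
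\begin{equation}\label{3.1}
\|fg\|_{L^1_{t,s}}\le\|f\|_{E_+}\|g\|_{E_-}.
\end{equation}
Define
\[
\cU_\pm h(t,s)=\int_0^th\bigl(t',s\pm(t-t')\bigr)\,dt' ,
\]
so that $L_\mp\cU_\pm h=h$. Fubini's theorem yields
\begin{equation}\label{3.2}
\|\cU_\pm h\|_{E_\pm}\le\|h\|_{L^1_{t,s}},\qquad
\Bigl\|\int_0^tf\,dt'\Bigr\|_{L^\infty_{t,s}}\le\|f\|_{E_\pm}.
\end{equation}

\subsection{Littlewood--Paley theory}

\begin{lem}\label{L1}
{\rm(a)} If the spectrum of $f$ lies in $\{|\xi|\le C2^j\}$, then
\[
\|\na f\|_{p,E}\lesssim2^j\|f\|_{p,E},\qquad\|f\|_{\infty,E}\lesssim2^{j\sigma}\|f\|_{p,E}.
\]
Fourier multipliers which are smooth off the origin and homogeneous of degree zero are bounded on $\cB^\tau(E)$.

{\rm(b)} If $\tau>0$ and $f=\sum f_\ell$, with the spectrum of $f_\ell$ in $\{|\xi|\le C2^\ell\}$, then
\[
\|f\|_{\cB^\tau(E)}\lesssim\sum_\ell2^{\ell\tau}\|f_\ell\|_{p,E}.
\]
\end{lem}

\begin{proof}
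The norm of $E$ is invariant under translations in $s$. So Minkowski's inequality gives
\[
\|(K*f)(y')\|_E\le\int\|K(y'-y'',\cdot)\|_{L^1_s}\,\|f(y'')\|_E\,dy'' .
\]
Apply Young's inequality in $y'$ with $K=2^{jd}k(2^j\cdot)$ and $k$ a suitable Schwartz function. This proves (a). For (b), note that $\D_jf_\ell=0$ unless $j\le\ell+N$ with $N$ fixed, and that $\sum_{j\le\ell+N}2^{j\tau}\lesssim2^{\ell\tau}$.
\end{proof}

By (a), the series $\sum\D_jf$ converges absolutely in the norm $\|\cdot\|_{\infty,E}$ when $f\in\cB(E)$, and $\cB(E)$ is complete. Splitting the series at $2^j|h|=1$ gives
\begin{equation}\label{3.3}
\|f\|_{\infty,E}+\sup_{h\ne0}|h|^{-\gamma}\|f(\cdot+h)-f\|_{\infty,E}\lesssim\|f\|_{\cB(E)} .
\end{equation}

\begin{lem}\label{L2}
Suppose that $\|fg\|_{E_3}\le\|f\|_{E_1}\|g\|_{E_2}$. Then
\begin{align}
\|fg\|_{\cB(E_3)}&\lesssim\|f\|_{\cB(E_1)}\|g\|_{\cB(E_2)},\label{3.4}\\
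\|fg\|_{\cB^\tau(E_3)}&\lesssim\|f\|_{\cB^\sigma(E_1)}\|g\|_{\cB^\tau(E_2)}\qquad(0<\tau\le\sigma).\label{3.5}
\end{align}
\end{lem}

\begin{proof}
Write $fg=\sum_\ell(S_\ell f\,\D_\ell g+\D_\ell f\,S_{\ell+1}g)$. For any $\tau>0$, Lemma \ref{L1}(b) bounds $\|fg\|_{\cB^\tau(E_3)}$ by a multiple of
\[
\sum_\ell2^{\ell\tau}\bigl(\|S_\ell f\|_{\infty,E_1}\|\D_\ell g\|_{p,E_2}+\|\D_\ell f\|_{p,E_1}\|S_{\ell+1}g\|_{\infty,E_2}\bigr).
\]
By Lemma \ref{L1}(a), $\|S_\ell f\|_{\infty,E_1}\lesssim\|f\|_{\cB^\sigma(E_1)}$, and likewise for $g$. Taking $\tau=\sigma$ and $\tau=\sigma+\gamma$ gives \eqref{3.4}. For \eqref{3.5}, use instead $\|S_{\ell+1}g\|_{\infty,E_2}\lesssim2^{\ell(\sigma-\tau)}\|g\|_{\cB^\tau(E_2)}$.
\end{proof}

\begin{lem}\label{L3}
The operators
\[
\cI h(y)=\int_0^sh(y',s')\,ds'\qquad\text{and}\qquad h\mapsto\int_{-\infty}^0h(y',s')\,ds'
\]
are bounded from $\cB(L^1_s)$ to $\cB(L^\infty_s)$.
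\end{lem}

\begin{proof}
The image of $\D_\ell h$ under either operator has spectrum in $\{|\xi|\le C2^\ell\}$. Its $\|\cdot\|_{p,L^\infty_s}$ norm is at most $\|\D_\ell h\|_{p,L^1_s}$. Now apply Lemma \ref{L1}(b).
\end{proof}

\section{$L^1_{t,s}$ estimate of $\na F$}

From now on we write
\[
A=\na Y,\qquad V^\pm=\na\zeta^\pm,\qquad H=\na F,\qquad \|H\|:=\|H\|_{\cB(L^1_{t,s})} .
\]

\subsection{The wave equation}

\begin{prop}\label{p1}
Let $\cE_0$ and $\|H\|$ be finite, and let $\zeta_0^+-\zeta_0^-=2\p_sY_0$. Then the solution of $Y_{tt}-Y_{ss}=-F$ with these data is of class $C^1$, and
\begin{equation}\label{4.1}
\|A\|_{\cB(L^\infty_{t,s})}+\sum_\pm\bigl(\|\zeta^\pm\|_{L^\infty}+\|V^\pm\|_{\cB(E_\pm)}\bigr)\lesssim\cE_0+\|H\| .
\end{equation}
\end{prop}

\begin{proof}
The series for $F$ converges in $L^\infty_{y'}(L^1_tL^\infty_s)$, because $\sup_s|\D_jF|\le\int|\p_s\D_jF|\,ds$. The solution is given by
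\begin{equation}\label{4.2}
\zeta^\pm=\zeta_0^\pm(y',s\pm t)-\cU_\pm F,\qquad Y=Y_0+\frac12\int_0^t(\zeta^++\zeta^-)\,dt' .
\end{equation}
These formulas commute with $\na$ and $\D_j$. Applying \eqref{3.2} for each $y'$, we get
\begin{align*}
\|\D_jV^\pm\|_{p,E_\pm}&\le\|\D_j\na\zeta_0^\pm\|_{p,L^1_s}+\|\D_jH\|_{p,L^1_{t,s}},\\
\|\D_jA\|_{p,L^\infty_{t,s}}&\le\|\D_j\na Y_0\|_{p,L^\infty_s}+\sum_\pm\|\D_jV^\pm\|_{p,E_\pm}.
\end{align*}
Also $\|\D_j\zeta^\pm\|_{L^\infty}\le\|\D_jV^\pm\|_{\infty,E_\pm}$. Summing in $j$ gives \eqref{4.1}. The series for $A$ and $\zeta^\pm$ converge uniformly and have continuous terms, so $Y\in C^1$.
\end{proof}

\subsection{The div-curl system for $F$}
Let
\[
P(A)[H]={\det}'(I+A)[H]-\tr H,\qquad Q(A)={\det}''(I+A).
\]
Both are polynomial in $A$, and $P(0)=0$.

Let $Y$ be as in Proposition \ref{p1}, and put $J=\det(I+A)$. We have $L_\pm A=V^\pm$ and $L_\mp V^\pm=-H$, with locally integrable right-hand sides. So $A$ and $V^\pm$ are absolutely continuous on almost every characteristic of $L_\mp$. On these lines the chain rule gives
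\begin{equation}\label{4.3}
L_\pm J={\det}'(I+A)[V^\pm],\qquad L_\mp L_\pm J=Q(A)[V^+,V^-]-\tr H-P(A)[H].
\end{equation}
By \eqref{2.3}, $L_\pm J$ vanishes at $t=0$. Hence $L_\pm J\equiv0$ if and only if the last expression in \eqref{4.3} is zero. The second and third lines of \eqref{2.2} are thus equivalent to
\begin{equation}\label{4.4}
\begin{aligned}
\tr H&=g:=Q(A)[V^+,V^-]-P(A)[H],\\
H-H^T&=W:=H^TA-A^TH .
\end{aligned}
\end{equation}

For a scalar $g$ and an antisymmetric matrix $W$, set
\[
\cR(g,W)_{ij}=\p_j\D^{-1}\Bigl(\p_ig+\sum_k\p_kW_{ik}\Bigr).
\]
This matrix is a gradient, and every gradient $H$ in our spaces satisfies
\begin{equation}\label{4.5}
H=\cR(\tr H,H-H^T).
\end{equation}
Conversely, suppose that $W$ is closed, that is, $\p_jW_{ik}+\p_iW_{kj}+\p_kW_{ji}=0$. A direct computation then shows that $H=\cR(g,W)$ satisfies $\tr H=g$ and $H-H^T=W$. The matrix $W$ in \eqref{4.4} is closed for any $F$ and $Y$, since
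\[
W_{jk}=\p_j(F\cdot\p_kY)-\p_k(F\cdot\p_jY).
\]
Therefore \eqref{2.2} is equivalent to the fixed point equation
\begin{equation}\label{4.6}
H=\Psi(H):=\cR(g,W),
\end{equation}
where $A$ and $V^\pm$ are computed from $H$ and the data by \eqref{4.2}.

\begin{prop}\label{p2}
Let $\eta\le1$. Consider two sets of data and two gradients $H,\widetilde H$, with $\cE_0,\widetilde\cE_0,\|H\|,\|\widetilde H\|\le\eta$. Let $\delta_0$ be the norm $\cE_0$ of the difference of the data. Then
\begin{equation}\label{4.7}
\|\Psi(H)\|\le C_1(\cE_0+\|H\|)^2,\qquad
\|\Psi(H)-\widetilde\Psi(\widetilde H)\|\le C_1\eta\,\bigl(\delta_0+\|H-\widetilde H\|\bigr).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{3.1} and \eqref{3.4},
\[
\|V^+\otimes V^-\|_{\cB(L^1_{t,s})}\lesssim\|V^+\|_{\cB(E_+)}\|V^-\|_{\cB(E_-)} .
\]
By \eqref{3.4} again, multiplication by an entry of $A$ has norm $\lesssim\|A\|_{\cB(L^\infty_{t,s})}$ on $\cB(L^1_{t,s})$. Each monomial in $g$ and $W$ is of the form $A^kV^+V^-$ with $k\ge0$, or $A^kH$ with $k\ge1$. Since $\cR$ is bounded by Lemma \ref{L1}, the first inequality follows from \eqref{4.1}.

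For the second, expand the difference of each monomial into terms with one differenced factor. Then apply \eqref{4.1} to the difference of the two wave equations.
\end{proof}

\section{The proof of Theorem \ref{T}}

Fix $\eta\le1$ with $8C_1\eta\le1$, and let $\e_0\le\eta$. By \eqref{4.7}, $\Psi$ is a contraction of the closed set of gradients with $\|H\|\le\eta$. Its fixed point satisfies
\[
\|H\|\le2C_1\cE_0^2+2C_1\eta\|H\| ,
\]
so that $\|H\|\le4C_1\cE_0^2$. Together with \eqref{4.1} this proves \eqref{2.4}. Property (ii) follows from \eqref{4.7} and \eqref{4.1}.

All the estimates remain valid when $\R^+$ is replaced by an interval $(0,T')$. Consider another solution as in (i). The norm of its $\na F$ over $(0,T')$ is continuous in $T'$ and vanishes at $T'=0$, by dominated convergence. As long as this norm is at most $\eta$, the two solutions coincide. The norm is then at most $4C_1\cE_0^2<\eta$. This proves (i).

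By \eqref{4.2},
\[
V^\pm(t,y',s\mp t)=\na\zeta_0^\pm(y)-\int_0^tH(t',y',s\mp t')\,dt' .
\]
Dominated convergence now gives (iii).

Finally, decrease $\e_0$ so that $|\na Y|\le\frac12$. Then $X(t,\cdot)$ is a $C^1$ diffeomorphism of $\R^d$. The functions $\zeta^\pm$ belong to $W^{1,1}_{\rm loc}$ in $(t,y)$, and $L_\pm X=\pm e+\zeta^\pm$. So the chain rule gives, almost everywhere,
\[
\bigl(\p_tz^\pm+(\mp e+z^\mp)\cdot\na z^\pm\bigr)\circ X=L_\mp\zeta^\pm=-F,\qquad(\dive z^\pm)\circ X=J^{-1}L_\pm J=0 .
\]
The second line of \eqref{2.2} says that $F\circ X^{-1}$ is curl free, hence a gradient. This proves (iv). \qed

\section{The proof of Theorem \ref{th1} and Theorem \ref{th2}}

We first estimate the Lagrangian data.

\begin{lem}\label{L4}
Let $z_0^\pm\in C_0\cap W^{1,1}_{\rm loc}$ be divergence free. Suppose that $X_0=y+Y_0$ satisfies the first two equations in \eqref{2.1}, with $|\na Y_0|\le\frac12$. Put
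\[
\zeta_0^\pm=z_0^\pm\circ X_0,\qquad G^\pm=(\na z_0^\pm)\circ X_0,\qquad\beta(y)=b_0(y',0).
\]
If $\kappa:=\sum_\pm\|G^\pm\|_{\cB(L^1_s)}+\|\beta\|_{\cB(L^\infty_s)}$ is small, then \eqref{2.3} holds and $\cE_0\lesssim\kappa$. Moreover, $(\na Y_0,\na\zeta_0^\pm)$ depends continuously on $(G^\pm,\beta)$ in these norms.
\end{lem}

\begin{proof}
The identities \eqref{2.3} follow from \eqref{2.1} and $\dive z_0^\pm=0$. The matrix $A_0=\na Y_0$ satisfies
\begin{equation}\label{6.1}
A_0=\beta\otimes e+\tfrac12\,\cI\bigl((G^+-G^-)(I+A_0)\bigr),\qquad\na\zeta_0^\pm=G^\pm(I+A_0).
\end{equation}
The linear map $A\mapsto\cI((G^+-G^-)A)$ has norm $O(\kappa)$ on $L^\infty$, by \eqref{3.3}. It also has norm $O(\kappa)$ on $\cB(L^\infty_s)$, by Lemmas \ref{L2} and \ref{L3}. So $A_0$ is given by a Neumann series which converges in $\cB(L^\infty_s)$, and all the claims follow.
\end{proof}

\subsection{The proof of Theorem \ref{th1}}
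Take $p=1$, and $\gamma=0$ except in Step 3. For a bounded function $a$ on $\R^d$ put
\[
\|a\|_\cM=\|a\|_{L^\infty}+\sum_j2^{j(d-1)}\|\D_ja\|_{1,L^\infty_s}.
\]
Lemma \ref{LA} in Appendix A provides $\delta>0$ such that composition with $(y+Y)^{\pm1}$ is uniformly bounded on $\dB\tau$, $0<\tau\le d$, whenever $\|\na Y\|_\cM\le\delta$. We may assume that $\delta$ is as small as we wish.

\smallskip\noindent{\bf Step 1. Existence.}
Consider the set of Lipschitz maps $Y$ with $Y(y',0)=0$ and $\|\na Y\|_\cM\le\delta$. It is convex. By the Arzel\`a--Ascoli theorem and Fatou's lemma it is compact for locally uniform convergence. The map $Y\mapsto\widetilde Y=\cI(b_0\circ(y+Y))$ is continuous on it, and
\[
\na\widetilde Y=\beta\otimes e+\cI\na\bigl(b_0\circ(y+Y)\bigr),\qquad\beta=\int_{-\infty}^0\p_db_0(y',x_d)\,dx_d .
\]
Lemmas \ref{L3} and \ref{LA} give $\|\na\widetilde Y\|_\cM\lesssim\e$. For small $c_0$, the Schauder--Tychonoff theorem yields a fixed point $Y_0$, which solves the first two equations in \eqref{2.1}.

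This solution is unique. Indeed, Bernstein's inequality in $x'$ gives
\[
\int_\R\|\na b_0(\cdot,x_d)\|_{L^\infty}\,dx_d\lesssim\e .
\]
So Gronwall's lemma applies to the field lines, written as graphs over the $x_d$ axis.

Lemmas \ref{LA} and \ref{L4} give $\cE_0\lesssim\e$, and Theorem \ref{T} provides a global solution. It satisfies $\|\na Y(t)\|_\cM\le\delta$ for all $t$. Since $p=1$, we have
\[
\sup_t\|\zeta^\pm(t)\|_{\dB d}\lesssim\|V^\pm\|_{\cB(E_\pm)},\qquad\|F\|_{L^1(\R^+;\dB d)}\lesssim\|H\| .
\]
Composing with $X^{-1}$ and using Lemma \ref{LA}, we obtain \eqref{1.4}.

\smallskip\noindent{\bf Step 2. Continuity.}
By \eqref{4.2}, $t\mapsto V^\pm(t)$ is continuous in $\dB{d-1}$. Also
\[
\|\D_j(A(t)-A(t'))\|_{1,L^\infty_s}\lesssim|t-t'|\,2^j\sum_\pm\|\D_jV^\pm\|_{1,E_\pm},
\]
so $t\mapsto A(t)$ is continuous in $\cB(L^\infty_s)$ by dominated convergence.

Let $z_{0,n}^\pm\to z_0^\pm$ in $\dB d$ and $t_n\to t$. The maps $X_{0,n}$ are uniformly Lipschitz, and every limit point solves the equations for $X_0$. Hence $X_{0,n}\to X_0$ locally uniformly. By Lemma \ref{LA}(b), $G_n^\pm\to G^\pm$ in $\dB{d-1}$, and $\beta_n\to\beta$ by Lemma \ref{L3}. Lemma \ref{L4} and Theorem \ref{T}(ii) then show that $X_n(t_n)\to X(t)$ locally uniformly, and that
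\[
V_n^\pm(t_n)\bigl(I+A_n(t_n)\bigr)^{-1}\to V^\pm(t)\bigl(I+A(t)\bigr)^{-1}\quad\text{in }\dB{d-1}.
\]
Composing with $X_n(t_n)^{-1}$ and using Lemma \ref{LA}(b) again, we get $z_n^\pm(t_n)\to z^\pm(t)$ in $\dB d$. This proves the time continuity in \eqref{1.3}, and also (ii).

\smallskip\noindent{\bf Step 3. Lipschitz data.}
Let $z_0^\pm\in\dB{d+1}$. After a dyadic rescaling, which preserves $\e$, we may assume $\|z_0^\pm\|_{\dB{d+1}}\le\e$. Lemma \ref{LA} with $\tau=d-1$ and $\tau=d$ shows that Lemma \ref{L4} and Theorem \ref{T} apply with $\gamma=1$. Then $\sum_j2^{jd}\|\D_jV^\pm(t)\|_{L^1}$ is bounded in $t$. So $V^\pm$ is bounded, and hence so is $\na z^\pm$. The scaling is compatible with the uniqueness proved next, so (iii) follows.

\smallskip\noindent{\bf Step 4. Uniqueness.}
Now let $(z^\pm,\na q)$ be any solution on $[0,T]$ with the regularity \eqref{1.3} and the same data. We show that it comes from a solution of \eqref{2.2}. Fix a small constant $\eta'\ll\delta$. By \eqref{1.4} and a continuity argument in $T$, we may assume
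\[
\e+\|z^\pm\|_{L^\infty}+\|\na q\|_{L^1(0,T;\dB d)}\le\eta' .
\]

We first solve
\begin{equation}\label{6.2}
Y_{tt}-Y_{ss}=-(\na q)(t,y+Y)
\end{equation}
with the data $(Y_0,\zeta_0^\pm)$ of Step 1. Consider the compact convex set of Lipschitz maps with $Y(0)=Y_0$, $|Y_t|\le\delta$ and $\sup_t\|\na Y(t)\|_\cM\le\delta$. For such $Y$, the force $F=(\na q)(t,y+Y)$ satisfies $\|\na F\|\lesssim\eta'$ by Lemma \ref{LA}. By Proposition \ref{p1}, the solution of the linear wave equation with this force lies in the same set. It depends continuously on $Y$, because $\na q\in L^1(0,T;C_0)$. The Schauder--Tychonoff theorem gives a solution of \eqref{6.2} for which the left side of \eqref{4.1} is $O(\eta')$.

Put $X=y+Y$, $w^\pm=(L_\pm Y)\circ X^{-1}$ and $r^\pm=z^\pm-w^\pm$. By the chain rule,
\[
\p_tw^\pm+(\mp e+w^\mp)\cdot\na w^\pm=-\na q .
\]
The functions $r^\pm$ are bounded and continuous, belong to $W^{1,1}_{\rm loc}$, and vanish at $t=0$. Subtracting from \eqref{1.2} and using $\dive z^\mp=0$, we find
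\begin{equation}\label{6.3}
\p_t|r^\pm|+\dive\bigl((\mp e+z^\mp)|r^\pm|\bigr)\le|r^\mp|\,|\na w^\pm| .
\end{equation}

Let $a_\pm(t,x)=(X(t)^{-1}(x))_d\pm t$. Bernstein's inequality in $y'$ gives $|\na w^\pm|\le\Lambda_\pm(a_\pm)$, where
\[
\Lambda_\pm(a)=C\sum_j2^{j(d-1)}\int_{\R^{d-1}}\sup_t|\D_jV^\pm(t,y',a\mp t)|\,dy',\qquad\|\Lambda_\pm\|_{L^1}\lesssim\eta' .
\]
We use weights in the spirit of Alinhac's ghost weight, as in \cite{CL}:
\[
\varphi_+=\int_{-\infty}^{a_-}\Lambda_-(a)\,da,\qquad\varphi_-=\int_{a_+}^\infty\Lambda_+(a)\,da .
\]
We have $\na a_\pm=e+O(\delta)$ and $\p_ta_\pm=\pm1+O(\delta)$. Therefore
\[
0\le\varphi_\pm\le C\eta',\qquad\bigl(\p_t+(\mp e+z^\mp)\cdot\na\bigr)\varphi_\pm\le-\Lambda_\mp(a_\mp).
\]
Multiply \eqref{6.3} by $\varphi_\pm$ and integrate over $K=\{0<t<T,\ |x|<R-2t\}$. The speeds are at most $2$, so the boundary terms have a favourable sign. We obtain
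\[
\int_K\Lambda_\mp(a_\mp)|r^\pm|\le C\eta'\int_K\Lambda_\pm(a_\pm)|r^\mp| .
\]
Both integrals are finite, so both vanish if $C\eta'<1$. Since $R$ is arbitrary, the right side of \eqref{6.3} is zero. Integrating \eqref{6.3} over the same cones gives $r^\pm=0$.

Thus $L_\pm Y=z^\pm\circ X$. As $z^\pm$ is divergence free and $F=(\na q)\circ X$, the pair $(Y,F)$ solves \eqref{2.2}. By Theorem \ref{T}(i) it is the solution of Step 1. This completes the proof of Theorem \ref{th1}. \qed

\subsection{The proof of Theorem \ref{th2}}
Now $d=3$. Choose $p>1$ so large that $\sigma+\gamma<\alpha$. Constants may depend on $D,M,\alpha,\gamma$.

\smallskip\noindent{\bf Step 1. The data.}
By the Biot--Savart law and \eqref{B.1} in Appendix B,
\[
|z_0^\pm(x)|\lesssim\e\langle x\rangle^{-2},\qquad|\na z_0^\pm(x)|\lesssim\e\langle x\rangle^{-3}.
\]
If $|h|\le2$ and $x,x+h$ lie on the same side of $\p D$, we also have
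\[
|\na z_0^\pm(x+h)-\na z_0^\pm(x)|\lesssim\e\langle x\rangle^{-3}|h|^\alpha .
\]
In particular $B_0$ is Lipschitz, and its third component is at least $\frac12$. So $X_0$ is well defined, and Gronwall's lemma gives $|\na Y_0|\lesssim\e$. Since $X_0(0)=0$, we have $|X_0(y)|\sim|y|$. Hence, for $|h|\le1$,
\[
|G^\pm(y+h)-G^\pm(y)|\lesssim\e\langle y\rangle^{-3}\bigl(|h|^\alpha+\mathbf 1_{\{\dist(X_0(y),\p D)<2|h|\}}\bigr).
\]
The curves $s\mapsto X_0(y',s)$ are field lines. Integrating in $s$ and using Definition \ref{def1}, we get
\[
\|G^\pm\|_{p,L^1_s}\lesssim\e,\qquad\|G^\pm(\cdot+h)-G^\pm\|_{p,L^1_s}\lesssim\e|h|^\alpha .
\]
The kernel of $\D_j$ has mean zero, so $\|\D_jG^\pm\|_{p,L^1_s}\lesssim\e\min(1,2^{-j\alpha})$. In the same way, $\|\D_j\beta\|_{p,L^\infty_s}\lesssim\e\min(1,2^{-j})$.

Since $0<\sigma<\sigma+\gamma<\alpha$, Lemma \ref{L4} gives $\cE_0\lesssim\e$, and Theorem \ref{T} provides a global solution. By \eqref{3.3},
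\begin{equation}\label{6.4}
\sup_t\|A(t)\|_{C^\gamma}+\|V^\pm\|_{\infty,E_\pm}+\sup_{h\neq0}|h|^{-\gamma}\|V^\pm(\cdot+h)-V^\pm\|_{\infty,E_\pm}\lesssim\e .
\end{equation}
The curve $t\mapsto X(t,y\mp te)$ has velocity $u\mp B$. So the maps
\[
\Phi^\pm_t=X(t,\cdot\mp te)\circ X_0^{-1}
\]
are flows of $u\mp B$, and they satisfy the first bound in \eqref{1.5}. The domain $\widetilde D=X_0^{-1}(D)$ is of class $C^{1,\gamma}$, with constants independent of the data.

\smallskip\noindent{\bf Step 2. Piecewise H\"older regularity.}
We treat $V^+$; the other case is symmetric. Let
\[
\Omega=(I+A)^TV^+-(V^+)^T(I+A).
\]
The second line of \eqref{2.2} gives $L_-\Omega=(V^-)^TV^+-(V^+)^TV^-$. The third line gives $\tr V^+=-P(A)[V^+]$. By \eqref{4.5}, $V^+$ therefore solves the linear equation
\begin{equation}\label{6.5}
V^+=V_*+\cT V^+,\qquad V_*(t,y)=\cR(0,\Omega_0)(y+te),
\end{equation}
where
\[
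\cT V=\cR\Bigl(-P(A)[V],\ V^TA-A^TV+\cU_+\bigl((V^-)^TV-V^TV^-\bigr)\Bigr).
\]
The initial value
\[
\Omega_0=(\na X_0)^T\bigl[(\na z_0^+-(\na z_0^+)^T)\circ X_0\bigr]\na X_0
\]
is supported in the closure of $\widetilde D$. Its norms in $C^\gamma_{\widetilde D}$ and in $\cB(L^1_s)$ are $O(\e)$.

By \eqref{3.1}, \eqref{3.2} and \eqref{3.4}, $\cT$ has norm $O(\e)$ on $\cB(E_+)$. Hence $V^+=\sum_n\cT^nV_*$. We claim that $\cT$ also has norm $O(\e)$ for
\[
\|V\|_*=\|V\|_{\cB(E_+)}+\operatorname*{ess\,sup}_t\|V(t,\cdot-te)\|_{C^\gamma_{\widetilde D}} .
\]
Products with $A$ are controlled by \eqref{6.4}. For the integral term, let $y$ and $y+h$ lie on the same side of $\p\widetilde D$. We have
\[
\cU_+(V^-V)(t,y-te)=\int_0^tV^-(t',y-t'e)\,V(t',y-t'e)\,dt' .
\]
The line $t'\mapsto y-t'e$ is transversal to the characteristics of $V^-$. So the integral of $|V^-|$ along it is at most $\|V^-\|_{\infty,E_-}$, and the same holds for $V^-(\cdot+h)-V^-$. By \eqref{6.4}, the displayed quantity is $O(\e\|V\|_*)$, and its increment between $y$ and $y+h$ is $O(\e|h|^\gamma\|V\|_*)$. Finally, $\cR$ is bounded for $\|\cdot\|_*$ by Lemma \ref{LB}. This proves the claim.

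It follows that $\|V^+\|_*\lesssim\e$. Since $\na z^\pm=\bigl(V^\pm(I+A)^{-1}\bigr)\circ X^{-1}$, the second bound in \eqref{1.5} follows.

\smallskip\noindent{\bf Step 3. Finite energy and uniqueness.}
We now know that $|V^\pm|\lesssim\e$. The operator $\cR$ is bounded on $L^{6/5}$. So $\cT$ has norm $O(\e)$ for the norm $\sup_te^{-t}\|V(t)\|_{L^{6/5}}$ as well. As $\Omega_0$ is bounded with compact support, the series for $V^+$ converges in this norm, and likewise for $V^-$. Sobolev's inequality gives $z^\pm\in L^\infty_{\rm loc}([0,\infty);L^2)$.

If $r^\pm$ is the difference of two solutions in $L^\infty_{\rm loc}(L^2\cap W^{1,\infty})$, the energy estimate reads
\[
\frac d{dt}\sum_\pm\|r^\pm\|_{L^2}^2\lesssim\Bigl(\sum_\pm\|\na z^\pm\|_{L^\infty}\Bigr)\sum_\pm\|r^\pm\|_{L^2}^2 .
\]
This gives uniqueness and completes the proof of Theorem \ref{th2}. \qed

\appendix

\section{Composition in $\dB\tau$}

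\begin{lem}\label{LA}
There is $\delta>0$ with the following properties.
\begin{itemize}
\item[(a)] If $X=y+Y$ with $\|\na Y\|_\cM\le\delta$, and $0<\tau\le d$, then
\[
\|f\circ X\|_{\dB\tau}+\|f\circ X^{-1}\|_{\dB\tau}\le C_\tau\|f\|_{\dB\tau}.
\]
\item[(b)] If such maps $X_n$ converge to $X$ locally uniformly, and $f_n\to f$ in $\dB{d-1}$, then $f_n\circ X_n^{\pm1}\to f\circ X^{\pm1}$ in $\dB{d-1}$.
\end{itemize}
\end{lem}

\begin{proof}
If $\|a\|_\cM<\infty$, then $a-\sum\D_ja$ is bounded and has spectrum at the origin, so it is constant. By Lemma \ref{L2}, $\cM$ is therefore an algebra, and its elements are multipliers of $\dB\tau$ for $0<\tau\le d-1$. For small $\delta$, the matrices $\na X$ and $(\na X)^{-1}$ are bounded in $\cM$.

For $0<\tau<1$, the norm of $\dB\tau$ is equivalent to
\[
\iint\frac{|f(x)-f(\tilde x)|}{|x-\tilde x|^{d+\tau}}\,dx\,d\tilde x .
\]
So (a) holds in this range, since $X$ is bi-Lipschitz. The identities
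\[
\na(f\circ X)=\bigl((\na f)\circ X\bigr)\na X,\qquad\na(f\circ X^{-1})=\bigl(\na f\,(\na X)^{-1}\bigr)\circ X^{-1}
\]
show that (a) for some $\tau\le d-1$ implies (a) for $\tau+1$. In particular (a) holds for $1<\tau<2$. For $\tau=1$, interpolation between $\tau=\frac12$ and $\tau=\frac32$ gives
\[
\|(\D_jf)\circ X^{\pm1}\|_{\dB1}\lesssim2^j\|\D_jf\|_{L^1},
\]
and we sum in $j$. The remaining values of $\tau$ follow by induction.

By (a) and density, it is enough to prove (b) when $f_n=f\in C_c^\infty$. Then $f\circ X_n^{\pm1}$ converges in $L^1$ and is bounded in $\dB d$. We conclude with the inequality $\|h\|_{\dB{d-1}}\lesssim\|h\|_{L^1}^{1/d}\|h\|_{\dB d}^{1-1/d}$.
\end{proof}

\section{Singular integrals on piecewise H\"older functions}

We use the Main Lemma of \cite{MOV}. Let $U\subset\R^3$ be a bounded domain of class $C^{1,\gamma}$, $0<\gamma<1$, and let $T$ be a smooth homogeneous Calder\'on--Zygmund operator with even kernel. Then
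\begin{equation}\label{B.1}
\|T(f\mathbf 1_U)\|_{C^\gamma_U}\le C\|f\|_{C^\gamma(U)} .
\end{equation}
The constant depends only on $T$, $\gamma$, the diameter of $U$ and the $C^{1,\gamma}$ charts of $\p U$. The estimate applies to $T=\p_i\p_j\D^{-1}$, which is such an operator plus a multiple of the identity.

\begin{lem}\label{LB}
For $U$ as above and $T=\p_i\p_j\D^{-1}$,
\[
\|Tf\|_{C^\gamma_U}\lesssim\|f\|_{C^\gamma_U}+\|f\|_{\cB(L^1_s)} .
\]
\end{lem}

\begin{proof}
Extend $f$ from the exterior of $U$ to a function $f_1\in C^\gamma(\R^3)$, and write $f=f_1+f_2\mathbf 1_U$. The H\"older norms of $f_1$ and $f_2$ are controlled by $\|f\|_{C^\gamma_U}$. Then
\[
Tf=T(f_2\mathbf 1_U)+T(1-S_0)f_1+TS_0f-TS_0(f_2\mathbf 1_U).
\]
The first term is bounded by \eqref{B.1}. The second is in $C^\gamma(\R^3)$, by the dyadic characterization of H\"older spaces. The last two terms are Lipschitz, with the required bounds, because for $j<0$
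\[
\|\D_jf\|_{L^\infty}\lesssim2^{j(1+\sigma)}\|\D_jf\|_{p,L^1_s},\qquad\|\D_j(f_2\mathbf 1_U)\|_{L^\infty}\lesssim2^{3j}\|f_2\|_{L^1(U)} .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AZ} H. Abidi and P. Zhang, On the global solution of a 3-D MHD system with initial data near equilibrium, {\it Comm. Pure Appl. Math.} 70 (2017).
\bibitem{AK} L. Andersson and L. Kapitanski, Cauchy problem for incompressible neo-Hookean materials, {\it Arch. Ration. Mech. Anal.} 247 (2023).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, {\it Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{BSS} C. Bardos, C. Sulem and P.-L. Sulem, Longtime dynamics of a conductive fluid in the presence of a strong magnetic field, {\it Trans. Amer. Math. Soc.} 305 (1988).
\bibitem{BC} A. Bertozzi and P. Constantin, Global regularity for vortex patches, {\it Comm. Math. Phys.} 152 (1993).
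\bibitem{BL} J. Bourgain and D. Li, Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces, {\it Invent. Math.} 201 (2015).
\bibitem{Cai} Y. Cai, Global nonlinear stability of the plasma-vacuum free boundary problem for the 2D ideal incompressible MHD, arXiv:2609.10009.
\bibitem{CL} Y. Cai and Z. Lei, Global well-posedness of the incompressible magnetohydrodynamics, {\it Arch. Ration. Mech. Anal.} 228 (2018).
\bibitem{CL2} Y. Cai and Z. Lei, Global current-vortex sheets in the two-dimensional ideal incompressible MHD, arXiv:2410.20782.
\bibitem{Ch} J.-Y. Chemin, Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels, {\it Ann. Sci. \'Ecole Norm. Sup.} 26 (1993).
\bibitem{DM} R. Danchin and P. B. Mucha, A Lagrangian approach for the incompressible Navier--Stokes equations with variable density, {\it Comm. Pure Appl. Math.} 65 (2012).
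\bibitem{EM} D. Ebin and J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, {\it Ann. of Math.} 92 (1970).
\bibitem{GS} P. Gamblin and X. Saint Raymond, On three-dimensional vortex patches, {\it Bull. Soc. Math. France} 123 (1995).
\bibitem{HXY} L.-B. He, L. Xu and P. Yu, On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves, {\it Ann. PDE} 4 (2018).
\bibitem{Hm} T. Hmidi, On the Yudovich solutions for the ideal MHD equations, {\it Nonlinearity} 27 (2014).
\bibitem{JRZ} F. Jiang, X. Ren and Y. Zhou, On global-in-time solutions of incompressible MHD equations with small Alfv\'en numbers, arXiv:2604.23735.
\bibitem{KT} M. Keel and T. Tao, Local and global well-posedness of wave maps on $\R^{1+1}$ for rough data, {\it Int. Math. Res. Not.} (1998).
\bibitem{LXZ} F. Lin, L. Xu and P. Zhang, Global small solutions of 2-D incompressible MHD system, {\it J. Differential Equations} 259 (2015).
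\bibitem{MOV} J. Mateu, J. Orobitg and J. Verdera, Extra cancellation of even Calder\'on--Zygmund operators and quasiconformal mappings, {\it J. Math. Pures Appl.} 91 (2009).
\bibitem{MY} C. Miao and B. Yuan, Well-posedness of the ideal MHD system in critical Besov spaces, {\it Methods Appl. Anal.} 13 (2006).
\bibitem{WZ} D. Wei and Z. Zhang, Global well-posedness of the MHD equations in a homogeneous magnetic field, {\it Anal. PDE} 10 (2017).
\bibitem{HZ} H. Zhang, Local well-posedness for incompressible neo-Hookean elastic equations in almost critical Sobolev spaces, arXiv preprint.
\bibitem{ZZ} Z. Zhang and Y. Zhou, Global well-posedness for incompressible Hookean elastodynamics in the critical Besov spaces, arXiv preprint.
\bibitem{ZF} V. Zheligovsky and U. Frisch, Time-analyticity of Lagrangian particle trajectories in ideal fluid flow, {\it J. Fluid Mech.} 749 (2014).
\end{thebibliography}

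\end{document}
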